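\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\one}{\mathbf{1}}

\title{Deterministic counting in hypergraphs up to the optimal degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give deterministic approximate counting algorithms for proper $q$-colourings, independent sets and CNF solutions ($q=2$ for the last two) on $k$-uniform hypergraphs of maximum degree $\Delta$. They work when $\Delta\le cq^{k/2}$, and on linear hypergraphs when $\Delta\le cq^{k-1}/k$, where $c>0$ is an absolute constant. The first bound matches known hardness results up to the constant. For colourings and CNF formulas the second doubles the best known exponent, even allowing randomness, and we show that it is optimal for CNF formulas up to the constant. We also show that the threshold for randomised counting of independent sets in linear hypergraphs has order $2^k$.
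\end{abstract}

\maketitle

\section{Introduction}

Up to what degree can the colourings or independent sets of a hypergraph be counted approximately in polynomial time, and does randomness help? Feng, Guo, Wang, Wang and Yin \cite{FGWWY} approached these questions by derandomising Markov chains. On $k$-uniform hypergraphs of maximum degree $\Delta$, they gave a deterministic fully polynomial-time approximation scheme (FPTAS) for independent sets up to degrees of order $2^{k/2}/k^2$, and for $q$-colourings up to roughly $q^{k/3}$. On \emph{linear} hypergraphs, where two edges share at most one vertex, they reached roughly $2^{k/(1+\delta)}$ and $q^{k/(2+\delta)}$.

After progress by Wang and Yin \cite{WY}, the correct exponent for general constraint systems was found by Liu, Wang, Yin, Zhang and Zhou \cite{LWYZZ}. Their FPTAS requires $4\ee p(d+1)^2\le1$, where $p$ bounds the violation probabilities and $d$ is the dependency degree. As $d$ can be $k(\Delta-1)$, this allows degrees of order $2^{k/2}/k$ for independent sets and $q^{(k-1)/2}/k$ for colourings.

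Two gaps remained. These bounds are below the known hardness thresholds by factors of $k$ and $k\sqrt q$. For colourings and CNF formulas on linear hypergraphs the gap was exponential, as algorithms stopped near $q^{k/2}$ and hardness began near $q^k$. We reduce the first gap to a constant factor and determine the exponent in the second.

\subsection{Our contributions}
A \emph{$(k,q,\Delta)$-instance} is a $k$-uniform hypergraph $H=(V,\cE)$ of maximum degree at most $\Delta$, with a forbidden set $B_e\subseteq[q]^e$ for each edge $e$, such that distinct members of $B_e$ differ at every vertex of $e$. An assignment $x\in[q]^V$ \emph{satisfies} $e$ if $x_e\notin B_e$, and is a \emph{solution} if it satisfies every edge. This is the setting of DP-colouring \cite{BK}. It includes proper colourings and, with $q=2$ and $|B_e|=1$, independent sets and $k$-CNF formulas. The parameters $k,q,\Delta$ are constants.

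\subsubsection{General hypergraphs}

\begin{theorem}\label{thm:general}
Let $k,q\ge2$ and $\Delta\le10^{-5}q^{k/2}$. The number of solutions of a $(k,q,\Delta)$-instance admits an FPTAS. For $k\ge110$, the condition $\Delta\le q^{k/2}/50$ suffices.
\end{theorem}

This is optimal up to the constant. Approximation is $\mathbf{NP}$-hard for independent sets when $\Delta\ge5\cdot2^{k/2}$ \cite{BGGGS}, and for colourings when $\Delta\ge5q^{k/2}$ and $q,k\ge4$ are even \cite{GGW}. To our knowledge this order was previously attained only for independent sets, by the randomised scheme (FPRAS) of Hermon, Sly and Zhang \cite{HSZ}.

\subsubsection{Linear hypergraphs}

\begin{theorem}\label{thm:linear}
There is an absolute constant $c>0$ such that, for all $k,q\ge2$ and $\Delta\le cq^{k-1}/k$, the number of solutions of a linear $(k,q,\Delta)$-instance admits an FPTAS. One can take $c=1/100$ when $k$ is at least an absolute constant $k_0$.
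\end{theorem}

Up to the constant, this is the whole range in which the local lemma guarantees a solution. The factor $1/k$ cannot be removed.

\begin{theorem}\label{thm:hard}
Let $k\ge3$ and $\Delta\ge2^{k+2}/(k-1)+2$. Unless $\mathbf{NP}=\mathbf{RP}$, there is no FPRAS for the number of solutions of linear $k$-CNF formulas of maximum degree at most $\Delta$.
\end{theorem}

The reduction uses literals of both signs. Independent sets, which correspond to monotone formulas, remain tractable for longer.

\begin{theorem}\label{thm:glauber}
Let $k\ge4$ and $\Delta<\frac{k-3}{k-1}2^{k-1}$. On linear $k$-uniform hypergraphs of maximum degree at most $\Delta$, the Glauber dynamics for uniform independent sets has spectral gap $\Omega(1/|V|)$, and the number of independent sets admits an FPRAS.
\end{theorem}

Qiu and Wang \cite{QW} proved hardness for $\Delta\ge5\cdot2^{k-1}+1$, so this is optimal up to a factor $5+o(1)$. Table~\ref{tab} collects the bounds.

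\begin{table}[ht]
\centering\small
\begin{tabular}{|l|c|c|c|}
\hline
Problem & Best previous & This work & Hardness\\ \hline\hline
Independent sets & $2^{k/2}/k$ \cite{LWYZZ} & $2^{k/2}$ & $2^{k/2}$ \cite{BGGGS}\\
$k$-CNF & $2^{k/2}/k$ \cite{LWYZZ} & $2^{k/2}$ & $2^{k/2}$ \cite{BGGGS}\\
Colourings & $q^{(k-1)/2}/k$ \cite{LWYZZ} & $q^{k/2}$ & $q^{k/2}$ \cite{GGW}\\ \hline
Linear $k$-CNF & $2^{k/2}/k$ \cite{LWYZZ} & $2^k/k$ & $2^k/k$ (Theorem~\ref{thm:hard})\\
Linear colourings & $q^{(k-1)/2}/k$ \cite{LWYZZ} & $q^{k-1}/k$ & $q^{k-1}$ (Remark~\ref{rem:potts})\\
Linear independent sets & $2^{k/(1+\delta)}/k^3$ \cite{FGWWY} & $2^k/k$ & $2^k$ \cite{QW}\\
\quad the same, randomised & $2^k/k^2$ \cite{HSZ} & $2^k$ & $2^k$ \cite{QW}\\ \hline
\end{tabular}
\caption{Degree bounds up to absolute constants. Algorithms are deterministic except in the last row. Hardness for colourings has parity assumptions.}\label{tab}
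\end{table}

\subsection{Connection and comparisons with earlier methods}
Theorems~\ref{thm:general} and~\ref{thm:linear} use one algorithm. It solves a linear program whose unknowns are marginals on connected sets of logarithmic size. Linear programming entered this area with Moitra \cite{Moi}. His program, like that of \cite{WY}, encodes a particular coupling. Ours imposes only the local Gibbs conditions and one inequality from the local lemma.

To compare a feasible point with the true distribution, we take a sample from each and exchange them on a suitable set. This is van den Berg's disagreement percolation \cite{vdB}. Its direct use loses a factor exponential in $k$, because an edge has $2^k$ hybrids of the two samples. We avoid this loss by withdrawing earlier tests through inclusion--exclusion, so that few hybrids of an edge matter at any time. The use of a signed expansion is inspired by the $2$-tree expansion of \cite{LWYZZ}. On linear hypergraphs, single violations are too frequent to be expanded. There we absorb small clusters of violations into the exchanged set, and apply inclusion--exclusion only to the rare large or dense clusters.

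\subsection{Other related work}
Asymmetric counting local lemmas appear in \cite{Ach,JMP}, and colourings of linear hypergraphs are sampled in \cite{FGW}. On the basis of percolation thresholds, Helmuth, Perkins and Sarantis \cite{HPS} conjectured that independent sets can be counted up to degree $2^{k/2}+1$ for $k\ge9$, and up to $2^{k-1}/(k-1)+1$ in the linear case. Our deterministic results reach both orders, and Theorem~\ref{thm:glauber} exceeds the second bound for $k\ge5$. Its proof is a local-to-global argument in the manner of Knabe \cite{Kna}. See \cite{GJMPPS} for related work on the hard-core model beyond uniqueness.

\section{Preliminaries}

Put $p=q^{1-k}$ and $D=k\Delta$. A uniform assignment violates an edge with probability at most $p$, and a value at one vertex of $e$ is consistent with at most one member of $B_e$.

For $U\subseteq V$, let $N[U]$ be the union of $U$ and all edges meeting it, so that $|N[U]|\le D|U|$. An edge \emph{crosses} $U$ if it meets both $U$ and $V\setminus U$. For $A\subseteq\cE$, let $V(A)$ be the union of its edges. Two vertices are adjacent if they share an edge, and two edges are adjacent if they intersect. Connectivity refers to these relations. Unspecified choices follow a fixed order, and $O(\cdot)$ may depend on $k,q,\Delta$ unless we say otherwise.

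Until Section~\ref{sec:beyond} we assume $pD\le1/100$, as the hypotheses of Theorems~\ref{thm:general} and~\ref{thm:linear} allow. Then $p\le2p(1-2p)^D$, and the local lemma in its conditional form \cite{EL,HSS} gives
\begin{equation}\label{eq:lll}
\Pr[\,e\text{ is violated}\mid\text{all edges of }A\text{ are satisfied}\,]\le2p\qquad(A\subseteq\cE,\ e\in\cE)
\end{equation}
for a uniform assignment. Set $\kappa=(1-2p)^{-\Delta}$. Note that $\kappa^{2k}\le(1-4pD)^{-1}\le25/24$.

Let $\mu$ be uniform on the set $\Omega$ of solutions. For $W\subseteq V$, let $\mathrm{ext}_W(x)$ be the number of ways to reassign $x$ on $W$ so as to satisfy all edges meeting $W$. Put $\rho_W=q^{|W|}/\mathrm{ext}_W$, with $\rho_W=0$ where $\mathrm{ext}_W=0$. This function depends only on the values on $N[W]\setminus W$.

\begin{lemma}\label{lem:rho}
For every $W\subseteq V$ we have $\sum_x\mu(x)\rho_W(x)\le\kappa^{|W|}$.
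\end{lemma}

\begin{proof}
The sum $\sum_{x\in\Omega}\rho_W(x)$ counts the assignments that agree with some solution outside $W$. They all satisfy the edges disjoint from $W$. By \eqref{eq:lll}, imposing each of the at most $\Delta|W|$ other edges retains at least a fraction $1-2p$ of the solutions.
\end{proof}

\section{A linear program for deterministic counting}\label{sec:lp}

Impose the forbidden sets one at a time, treating those not yet imposed as empty. Then $|\Omega|/q^{|V|}$ is a product of $|\cE|$ factors, each at least $1-2p$. So it is enough to solve the following problem with additive error $\varepsilon/(4|\cE|)$: given an instance, a \emph{root} edge $e_0$ and a set $B\subseteq[q]^{e_0}$, estimate $\mu(x_{e_0}\in B)$.

Fix $L\ge k$. A set is \emph{local} if it lies in a connected set of at most $L$ vertices that contains $e_0$. There are at most $(2\ee D)^L$ local sets, since at most $(\ee D)^{j-1}$ connected sets of size $j$ contain a given vertex \cite{BCKL}.

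\begin{definition}
A signed measure $\nu$ on $[q]^V$ is \emph{$L$-admissible} if its marginal $\nu_U$ on each local set $U$ is a probability distribution and, whenever $N[W]\subseteq U$:
\begin{enumerate}
\item[(a)] $\nu_U$ vanishes on assignments that violate an edge meeting $W$, and gives equal mass to any two other assignments that agree outside $W$;
\item[(b)] $\sum_x\nu_U(x)\rho_W(x)\le\kappa^{|W|}$.
\end{enumerate}
\end{definition}

Given such a $\nu$, let $\PP=\nu\otimes\mu$, a signed measure on pairs $\omega=(X,Y)$, and let $\EE$ denote integration against it. On the coordinates in any one local set, $\PP$ is a probability distribution. With
\[
\phi_0=\one[X_{e_0}\in B]-\one[Y_{e_0}\in B],
\]
the error made by using $\nu$ in place of $\mu$ is $\EE\phi_0$.

\begin{proposition}\label{prop:lp}
Consider the $(k,q,\Delta)$-instances on a class of hypergraphs. Suppose that for each integer $s\ge1$ there is $L=O(s)$ such that every $L$-admissible measure has $|\EE\phi_0|\le3(3/4)^s$. Then the class admits an FPTAS.
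\end{proposition}

\begin{proof}
Let $\mathcal V$ be the span of the functions $q^{|U|-|V|}\one[x_U=\sigma]$, for local $U$ and $\sigma\in[q]^U$. We look for $\nu\in\mathcal V$. Its local marginals are explicit linear forms in the coefficients, so admissibility is a rational linear program of size $2^{O(L)}$. By Lemma~\ref{lem:rho}, $\mu$ is admissible. Its orthogonal projection onto $\mathcal V$ has the same local marginals, so the program is feasible. Find a feasible point with $s=O(\log(|\cE|/\varepsilon))$ and return $\nu(x_{e_0}\in B)$.
\end{proof}

For $S\subseteq V$, let $\omega^S$ result from exchanging $X_v$ and $Y_v$ for all $v\in S$. We say that $S$ \emph{breaks} $e$ if one of the two assignments in $\omega^S$ violates $e$. This event depends only on $S\cap e$ and $\omega_e$, and is unchanged if $\omega$ is first exchanged on all of $e$. An edge is \emph{alive} if some set breaks it. Writing $\pi_v$ for the unordered pair $\{X_v,Y_v\}$, this means that some $\beta\in B_e$ has $\beta_v\in\pi_v$ for all $v\in e$. Being alive is thus invariant under all exchanges.

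\begin{lemma}[exchange]\label{lem:swap}
Let $U\supseteq N[S]$ be local and let $\phi$ depend only on $\omega_U$. Suppose that, whenever $\phi(\omega)\ne0$ and both $X$ and $Y$ satisfy all edges meeting $S$, the set $S$ breaks no edge crossing it and $\phi(\omega^S)=-\phi(\omega)$. Then $\EE\phi=0$.
\end{lemma}

\begin{proof}
By (a), only such $\omega_U$ contribute. The map $\omega\mapsto\omega^S$ is an involution on them. It reverses the sign of $\phi$, and by (a) it preserves mass.
\end{proof}

\begin{lemma}[domination]\label{lem:dom}
If $N[W]$ is local, there is a signed measure $\PP^W$ of total mass at most $\kappa^{2|W|}$, under which $\omega_W$ is uniform and independent of the other coordinates, such that $\PP^W_U\ge\PP_U\ge0$ for every local $U\supseteq N[W]$.
\end{lemma}

\begin{proof}
Obtain $\nu^W$ by weighting $\nu$ by $\rho_W$ and then redrawing the coordinates in $W$ uniformly. If $\nu_U(x)>0$, then (a) gives $\nu_U(x)=\nu_{U\setminus W}(x)/\mathrm{ext}_W(x)=\nu^W_U(x)$. Elsewhere $\nu_U^W\ge0$. Condition (b) bounds the mass. Take $\PP^W=\nu^W\otimes\mu^W$.
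\end{proof}

\section{General hypergraphs}\label{sec:general}

Theorem~\ref{thm:general} follows from Proposition~\ref{prop:lp} and the next lemma.

\begin{lemma}\label{lem:general}
Under either hypothesis of Theorem~\ref{thm:general}, and with $L=3kD^2s$, every $L$-admissible measure has $|\EE\phi_0|\le2(3/4)^s$.
\end{lemma}

\subsection{The expansion}
Let $F_{e,K}$ be the indicator that $e$ crosses $K$ and is broken by $K$. We expand $\phi_0$ along a binary tree whose shape does not depend on $\omega$. A node carries a fixed set $W\subseteq V$, a \emph{core} $K\subseteq V$ that is a function of $\pi=(\pi_v)_v$, and a term $\phi_0\prod_e\phi_e$. At the root, $W=e_0$, $K=\varnothing$ and every $\phi_e=1$. An edge is \emph{heavy} if at least $k/4$ of its vertices lie in $W$, and \emph{light} otherwise.

The core grows by \emph{moves}, and between moves every light edge has $\phi_e=1-F_{e,K}$. The next move is chosen as follows.
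\begin{itemize}
\item If an unforced vertex $v$ lies in $e_0$ or in at least $kq$ offered edges, \emph{force} $v$. Put $U=\{v\}$ and $K'=K\cup U$.
\item Otherwise, if a heavy edge $f$ has not been offered, \emph{offer} $f$. Put $U=f$. Let $K'=K\cup f$ if $f$ is alive, and $K'=K$ if not.
\item If neither is possible, the node is a \emph{finished} leaf.
\end{itemize}
To make the move, go through the edges $e$ that contain a vertex of $U$ not forced in an earlier move. All other edges have $K'\cap e=K\cap e$. If $e$ is light when its turn comes, perform a \emph{step}, which splits the term according to
\[
\phi_e=1-F_{e,K}=(1-F_{e,K'})+(F_{e,K'}-F_{e,K}).
\]
The two children take the two summands as their $\phi_e$. The second child is a \emph{defect}, and there $W$ is enlarged as in the table, which also gives each step a \emph{hazard} $x$.
\begin{center}
\begin{tabular}{clll}
Type & Condition & Added to $W$ & Hazard\\ \hline
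1 & $e\cap W\ne\varnothing$ & $e$ & $8q^{-3k/4}$\\
2 & $e\cap W=\varnothing$, a vertex is forced & $e$ & $4p$\\
3 & $e\cap W=\varnothing$, $f$ is offered & $e\cup f$ & $16q^{-k}(3/4)^{|f\setminus(W\cup e)|}$
\end{tabular}
\end{center}
At the end of the move, $K$ becomes $K'$. The factor of a heavy edge never changes. A branch is \emph{cut off} at its $s$-th defect.

The terms at the leaves sum to $\phi_0$. All cores lie in $N[W]$, which is connected, and $|W|\le(2s+1)k$. Each term therefore depends only on the local set $N[N[W]]$.

\begin{lemma}\label{lem:finished}
The term $\phi$ at a finished leaf has $\EE\phi=0$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:swap} to $\phi\one[K=S]$ for each possible $S$. Exchanges fix $\pi$, and hence all present and past cores. As $e_0\subseteq S$, the factor $\phi_0$ changes sign. A heavy edge has been offered, so it lies in $S$ or is not alive. In both cases its factor is invariant and $F_{e,S}=0$. For a light edge, $\phi(\omega)\ne0$ gives $F_{e,S}(\omega)=0$. Also $F_{e,S}(\omega^S)=0$, because $X$ and $Y$ satisfy the edges meeting $S$.
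\end{proof}

\subsection{Analysis of the truncation error}

\begin{lemma}\label{lem:hazard}
If the defects leading to a cut-off leaf have hazards $x_1,\dots,x_s$, then its term satisfies $|\EE\phi|\le(25/24)^{2s+1}x_1\cdots x_s$.
\end{lemma}

\begin{proof}
Let $W_0=e_0$, and let $W_i$ be the value of $W$ after the $i$-th defect. Bound all factors other than the $s$ defects by $1$. By Lemma~\ref{lem:dom}, at a cost $\kappa^{2|W_s|}\le(25/24)^{2s+1}$, we may take $\omega$ to be uniform on $W_s$ and fixed elsewhere.

First condition on $\pi$. This fixes all cores, and the pairs in $W_s$ are ordered by independent fair bits. Put $\alpha_v(j)=\frac12(\one[X_v=j]+\one[Y_v=j])$. Suppose that the $i$-th defect is at $e$. Its factor vanishes unless one of four fixed hybrids of $X_e$ and $Y_e$ lies in $B_e$. So the average of its absolute value over the bits on $e\setminus W_{i-1}$ is at most
\[
\psi_i=4\sum_\beta\prod_{v\in e\setminus W_{i-1}}\alpha_v(\beta_v),
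\]
where $\beta\in B_e$ is required to have $\beta_v\in\pi_v$ on $e\cap W_{i-1}$. In type 3 we include in $\psi_i$ the further factor $\one[f\text{ is alive}]$, since otherwise $K'=K$. Integrating the bits from $i=s$ down to $i=1$ leaves $\prod_i\psi_i$, and $\psi_i$ depends only on $\pi_{W_i}$.

It now suffices to show that $\psi_i$ has mean at most $x_i$ given $\pi_{W_{i-1}}$. Each $\alpha_v(j)$ has mean $1/q$, which settles type 2. In type 1 there are at most two choices of $\beta$, and $|e\setminus W_{i-1}|\ge3k/4$.

In type 3, $f$ meets $W_{i-1}$, so at most two $\beta'\in B_f$ can make it alive. Fix one, and fix $u\in e\cap f$. The vertices of $e\setminus\{u\}$ contribute $q^{1-k}$ for each $\beta$. Since $\sum_\beta\alpha_u(\beta_u)\le1$, the vertex $u$ and the sum over $\beta$ contribute at most $\Pr[\beta'_u\in\pi_u]\le2/q$. Each $v\in f\setminus(W_{i-1}\cup e)$ contributes $\Pr[\beta'_v\in\pi_v]\le3/4$. The product is the stated hazard.
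\end{proof}

\begin{lemma}\label{lem:total}
The hazards of all steps on a branch sum to at most $s/4$.
\end{lemma}

\begin{proof}
At every step $|W|\le2ks$. Hence at most $2ks\Delta$ edges meet $W$, at most $8s\Delta$ are offered, and at most $k+8s\Delta/q$ vertices are forced.

A vertex is in at most $kq$ offers before it is forced, so each edge has at most $2k^2q$ steps. Type 1 occurs only if $k>4$, and contributes at most $32k^3s\Delta q^{1-3k/4}$. Type 2 contributes at most $4pD+32s\Delta^2q^{-k}$.

For type 3, fix an offer of $f$. As $W$ only grows, we can list $f$ as $u_1,\dots,u_k$ so that $f\setminus W$ is always an initial segment. For a type 3 step at $e$, let $i$ be least with $u_i\in e$. Then $u_i\notin W$, so $u_1,\dots,u_{i-1}\in f\setminus(W\cup e)$. The offer contributes at most $16q^{-k}\Delta\sum_i(3/4)^{i-1}\le64\Delta q^{-k}$, and all offers at most $512s\Delta^2q^{-k}$.

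If $\Delta\le cq^{k/2}$, the total is thus at most
\[
s\left(32ck^32^{1-k/4}+4ck2^{1-k/2}+544c^2\right).
\]
This is below $s/4$ for $c=10^{-5}$, as $k^32^{1-k/4}\le517$. It is also below $s/4$ for $c=1/50$ and $k\ge110$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:general}]
Walk down the tree, choosing the defect at a step of hazard $x$ with probability $4x/(1+4x)$. By Lemma~\ref{lem:total}, a given cut-off leaf is reached with probability at least $(4/\ee)^sx_1\cdots x_s$. These probabilities sum to at most $1$. Lemmas~\ref{lem:finished} and~\ref{lem:hazard} now give $|\EE\phi_0|\le(25/24)^{2s+1}(\ee/4)^s\le2(3/4)^s$.
\end{proof}

\section{Linear hypergraphs}\label{sec:linear}

In this section $H$ is linear. Theorem~\ref{thm:linear}, with $c=2^{-k_0}/100$, follows from Proposition~\ref{prop:lp} and the next two lemmas.

\begin{lemma}\label{lem:smallk}
If $pD\le2^{-k}/100$, then $|\EE\phi_0|\le\ee2^{-s}$ for every $L$-admissible measure, for a suitable $L=O(s)$.
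\end{lemma}

\begin{lemma}\label{lem:largek}
There is an absolute $k_0$ such that, if $k\ge k_0$ and $pD\le1/100$, then $|\EE\phi_0|\le2^{-s}$ for every $L$-admissible measure, for a suitable $L=O(s)$.
\end{lemma}

\subsection{Counting connected structures}
The \emph{excess} of a nonempty connected edge set $A$ is $\ex(A)=(k-1)|A|+1-|V(A)|$. If $A$ is listed so that its $i$-th edge meets the earlier ones in $j_i\ge1$ vertices for each $i\ge2$, then $\ex(A)=\sum_{i\ge2}(j_i-1)$. In particular, passing to a connected subset does not increase the excess.

\begin{lemma}\label{lem:count}
Fix $v\in V$. Each connected $A$ with $v\in V(A)$ can be assigned an integer $y$ with $\sqrt{\ex(A)}\le y\le\ex(A)$, so that at most $\ee^nD^{n-y}(k^2n^3)^y$ sets of $n$ edges are assigned $y$.
\end{lemma}

\begin{proof}
We list $A$, numbering vertices as they appear and starting from $v$. Each numbered vertex has $\Delta$ \emph{slots} holding its incident edges, and slots are ordered lexicographically. If an unlisted edge of $A$ has at least two numbered vertices, list it and call it a \emph{chord}. Otherwise list the unlisted edge of $A$ in the least slot. Let $y$ be the number of chords. Clearly $y\le\ex(A)$.

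Just before a non-chord is listed, every unlisted edge of $A$ has at most one numbered vertex. By linearity, listing an edge raises this count by at most one. So the $i$-th of a run of consecutive chords adds at most $i$ to the excess, and $\ex(A)\le y^2$.

The non-chords use increasing slots, which leaves at most $\binom{nD}{n-y}\le\ee^nD^{n-y}$ choices. A chord is determined by its position in the list and two vertex numbers.
\end{proof}

We also need a tree bound in the style of Koteck\'y and Preiss \cite{KP}. Suppose we are given finitely many \emph{items} $I$, each with a nonempty vertex set $V(I)$ and a weight $a(I)\ge0$. They always include the \emph{points}, which are single vertices of weight $1$. Treat $e_0$ as one further object, and call $I,I'$ adjacent if $V(I')$ meets $N[V(I)]$. A \emph{web} is a set of items that together with $e_0$ is connected.

\begin{lemma}\label{lem:web}
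Let $\ell\ge k$, and suppose that $\sum_{I:\,v\in V(I)}a(I)\ee^{|V(I)|/\ell}\le\Lambda$ for all $v$. Then
\[
\sum_{\text{webs }\mathcal W,\ |\mathcal W|\le n}2^{|\mathcal W|}\prod_{I\in\mathcal W}a(I)\le\ee(2\ell D\Lambda)^n.
\]
\end{lemma}

\begin{proof}
Put $\xi=1/(\ell D\Lambda)$. Weight a rooted tree of adjacent objects by the product of $\xi a(\cdot)$ over its non-root nodes. By induction on the depth, the trees rooted at $I$ have total weight at most
\[
\prod_{I'\text{ adjacent to }I}\bigl(1+\xi a(I')\ee^{|V(I')|/\ell}\bigr)\le\ee^{\xi\Lambda D|V(I)|}=\ee^{|V(I)|/\ell}.
\]
Apply this at $e_0$, and note that every web has a spanning tree.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smallk}]
Let $m=2(4kD)^2s$. Starting from $S=e_0$, repeatedly test an untested edge meeting $S$, and add it to $S$ if it is alive. Stop when no such edge remains or $|S|\ge m$. Outcomes with $|S|<m$ contribute zero to $\EE\phi_0$, by Lemma~\ref{lem:swap}. Let $\mathcal C$ be the union of the other outcomes. Choose $L=O(m)$ so that the union of the sets $N[S]$ of any two outcomes is local.

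Take as items the points and the connected sets $A$ of excess $0$, with $a(A)=(2^{k+1}p)^{|A|}$. Under the uniform measure an edge is alive with probability at most $2^kp$, even given $\omega$ at one of its vertices. By Lemma~\ref{lem:dom}, the outcomes in which given vertex-disjoint items $A_i$ are all found alive have mass at most $\prod_ia(A_i)$. By Lemma~\ref{lem:count}, the hypothesis of Lemma~\ref{lem:web} holds with $\ell=k$ and $\Lambda=2$.

Given an outcome in $\mathcal C$ and $s$ vertices of $S$, we build a web by treating these vertices $u$ in turn. Let $W$ be the union of $e_0$ and the items so far. Add the point $u$. If $u\notin N[W]$, also add a shortest chain of edges found alive from $u$ to $N[W]$. Being shortest, the chain avoids $W$ and has excess $0$. The web has at most $2s$ items, and a web $\mathcal W$ arises from at most $2^{|\mathcal W|}$ choices of the $s$ vertices. Hence $\binom ms\PP(\mathcal C)\le\ee(4kD)^{2s}$, so $\PP(\mathcal C)\le\ee2^{-s}$.
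\end{proof}

\subsection{Closures and witnesses}
The rest of the section proves Lemma~\ref{lem:largek}. Assume that $k$ is large, and set
\[
r=\lceil k^2\log_2q\rceil,\qquad g=\lfloor k/100\rfloor,\qquad R=kr+1,\qquad z=k(\log_2r+2).
\]
A connected edge set $A$ is \emph{small} if $|A|\le r$ and $\ex(A)\le g$.

Fix a \emph{core} $K\subseteq V$. For $P\subseteq V$, an edge $e$ is \emph{$P$-critical} if $e\not\subseteq K$, $e$ meets $K\cup P$, and $e$ is broken by $T$ or by $K\triangle T$ for some $T\subseteq P$. This depends only on $\omega_e$, $K\cap e$ and $P\cap e$, and is monotone in $P$. A \emph{derivation} is an edge set that can be listed as $e_1,\dots,e_n$ with each $e_i$ being $(e_1\cup\dots\cup e_{i-1})$-critical. Unions and components of derivations are derivations, and every nonempty derivation meets $K$. The \emph{closure} $A^*$ is the union of all derivations. Put $S_K=K\cup V(A^*)$.

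\begin{lemma}\label{lem:closure}
The set $S=S_K(\omega)$ breaks no edge crossing it, and $\omega^S$ has the same closure as $\omega$.
\end{lemma}

\begin{proof}
Let $P=V(A^*)$. The sets $T$ and $K\triangle T$ with $T\subseteq P$ form a group under symmetric difference, and $S$ belongs to it. An edge crossing $S$ is not $P$-critical, so no member of the group breaks it in $\omega$. The same then holds in $\omega^S$. An edge inside $S$ is broken by the same sets in $\omega$ and $\omega^S$. By induction along the list, $\omega$ and $\omega^S$ have the same derivations.
\end{proof}

A \emph{witness} is a connected derivation $A$ that is not small, but has a listing with last edge $e$ such that all components of $A\setminus\{e\}$ are small. There are at most $k$ such components, and they are vertex-disjoint. Hence
\begin{equation}\label{eq:witness}
|A|\le R\qquad\text{and}\qquad\ex(A)\le k+k(g-1)\le k^2/100.
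\end{equation}
A witness exists exactly when $A^*$ has a component that is not small, as one sees from the first initial segment of a listing of $A^*$ with such a component.

For $J\subseteq V$, let $G_K^J$ be the indicator that every witness for the core $K$ meets $J$. We record three identities. First, $G_K^K=1$. Second,
\begin{equation}\label{eq:switch}
G_K^J=G_{K'}^J\qquad\text{if }K\subseteq K'\subseteq K\cup J,
\end{equation}
since whether $A$ is a witness depends on $K$ only through $K\cap V(A)$. Third, for $v\in V$, with $J^+=J\cup\{v\}$ and $J^-=J\setminus\{v\}$,
\begin{equation}\label{eq:step}
G_K^{J^+}-G_K^{J^-}=G_K^{J^+}\,\one[\text{some witness $A$ has }V(A)\cap J^+=\{v\}].
\end{equation}

\subsection{Searching for witnesses}
We need to find all witnesses through a vertex without reading the whole ball of radius $R$ around it. A \emph{marked set} is a pair $(A,Z)$ with $A$ a nonempty connected edge set and $Z\subseteq V(A)$. It is \emph{active} for the core $K$ if every $e\in A$ is $(Z\cup V(A\setminus\{e\}))$-critical. If $A$ is a connected derivation, then $(A,\varnothing)$ is active. A \emph{skeleton} is a marked set with $A$ small. The next lemma is proved in Appendix~\ref{app}.

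\begin{lemma}\label{lem:tree}
Let $(A,Z)$ be an active skeleton.
\begin{enumerate}
\item[(i)] If $Z=\varnothing$, then $A$ can be listed, starting from any of its edges, so that each nonempty initial segment $A'$ carries an active skeleton $(A',Z')$ with $|Z'|\le z$.
\item[(ii)] Suppose that $W_1$ and $W_2$ meet $V(A)$, and $N[W_1]\cap N[W_2]=\varnothing$. Then there is an active skeleton $(A',Z')$, with $A'\subseteq A$ and $|Z'|\le|Z|+2z$, such that $V(A')$ avoids $W_1\cup W_2$ and meets both $N[W_1]$ and $N[W_2]$.
\end{enumerate}
\end{lemma}

To \emph{inspect} $e$ is to learn which subsets of $e$ break it. The following procedures skip all edges contained in the current core, and may inspect an edge again.
\begin{itemize}
\item $\mathsf{Explore}(u)$ inspects the edges at $u$. Whenever some of the edges it has inspected form an active skeleton $(A,Z)$ with $u\in V(A)$ and $|Z|\le z$, it inspects the edges meeting $V(A)$.
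\item $\mathsf{Search}(U)$ runs $\mathsf{Explore}$ from each vertex of $U$. In a second round it runs $\mathsf{Explore}$ from each vertex of each edge inspected in the first.
\end{itemize}
By Lemma~\ref{lem:tree}(i), $\mathsf{Explore}(u)$ inspects every small connected derivation through $u$, and the edges meeting it. Therefore $\mathsf{Search}(U)$ reveals every witness meeting $U$: the first round inspects its last edge, and the second round inspects the remaining components.

\subsection{The expansion}
A node of the expansion carries sets $K,J,Q$ and a term $\pm\phi_0\,\chi\,G_K^J$. Here $\chi$ is the indicator of the outcomes of the inspections so far, and $Q$ is the union of $e_0$ and the inspected edges. Initially $Q=e_0$ and $J=K=N[e_0]$, so that the term is $\phi_0$.

A \emph{step} at $v$ either \emph{closes} $v\in J$ or \emph{opens} $v\notin J$. It uses \eqref{eq:step} to split the term in two. In the regular part, $J$ becomes $J^-$ when closing and $J^+$ when opening, and nothing else changes. The other part, a \emph{defect}, has the right-hand side of \eqref{eq:step} in place of $G_K^J$, up to sign. We split it further by the outcomes of the following inspections.
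\begin{enumerate}
\item Run $\mathsf{Search}(\{v\})$ and \emph{select} a witness $A$ with $V(A)\cap J^+=\{v\}$. If there is none, the term is zero and is discarded.
\item Run $\mathsf{Search}(V(A))$. If some witness meets $V(A)$ and avoids $J^+$, the term is again zero and is discarded. Otherwise put $J=J^+\cup V(A)$, which does not change its value.
\end{enumerate}

Steps are grouped in \emph{phases}, each starting with $K=N[Q]$. A phase closes the vertices of $J$ one by one. If $J$ becomes empty without a defect, the node is a \emph{finished} leaf. After its first defect, the phase instead opens vertices of $N[Q]\setminus(K\cup J)$ until there are none. It then replaces $K$ by $N[Q]$, using \eqref{eq:switch}, and the next phase starts. A branch is \emph{cut off} when a completed defect leaves $|N[Q]|\ge m$, where $m=O(s)$ is chosen below and exceeds $|N[e_0]|$.

The set $N[Q]$ is connected and contains $J$ and $K$, and a defect adds $O(1)$ vertices to it. Every function we consider depends only on vertices within distance $R+1$ of $N[Q]$. Choose $L=O(m)$ so that the union of any two such neighbourhoods is local. The expansion has the following properties.
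\begin{enumerate}
\item[(P1)] \emph{A marked set that is active in a phase avoids all edges inspected in earlier phases.} Otherwise one of its edges would lie in the core.
\item[(P2)] \emph{The selected witnesses on a branch are vertex-disjoint.} For different phases this is (P1). Within a phase, earlier witnesses lie in $J$, and every defect but the first is at a vertex outside $J$.
\item[(P3)] \emph{A branch has at most $4m$ steps.} Steps occur at fewer than $m$ vertices. A vertex is opened at most once. By (P2), it enters $J$ at most twice and has at most one defective closing.
\item[(P4)] \emph{Finished leaves contribute zero.} Their last phase makes no inspection, so $Q\subseteq K$. Hence $\phi_0\chi$ changes sign when any $S\supseteq K$ is exchanged. The factor $G_K^\varnothing$ says that all components of the closure are small, in which case $S_K$ is within distance $r$ of $K$. By Lemma~\ref{lem:closure}, Lemma~\ref{lem:swap} applies to $\phi_0\chi G_K^\varnothing\one[S_K=S]$ for each $S$.
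\end{enumerate}

A word $b\in\{0,1\}^{4m}$ prescribes which steps are defects. For fixed $b$, the procedure is a decision tree on $\omega$. Let $\mathcal C_b$ be the union of its leaves that are cut off at the last $1$ of $b$. By (P3) and (P4),
\begin{equation}\label{eq:words}
|\EE\phi_0|\le\sum_b\PP(\mathcal C_b).
\end{equation}

\subsection{Analysis of the truncation error}
A marked set is \emph{found} at a leaf if, in some phase, it is active and all of its edges are inspected. Define
\[
w(A,Z)=2^{|Z|}(17p)^{|A|}(4q)^{\ex(A)}.
\]

\begin{lemma}\label{lem:found}
Fix $b$ and vertex-disjoint marked sets $(A_i,Z_i)$. The leaves at which all of them are found have total $\PP$-mass at most $\prod_iw(A_i,Z_i)$.
\end{lemma}

\begin{proof}
First fix a core and a marked set $(A,Z)$, and let $\omega$ be uniform. Put $P_e=e\cap(Z\cup V(A\setminus\{e\}))$. A vertex in $d\ge2$ edges of $A$ is in $d\le2(d-1)$ of these sets, so $\sum_e|P_e|\le|Z|+2(|A|+\ex(A))$. For $e$ to be $P_e$-critical, one of $4\cdot2^{|P_e|}$ fixed hybrids must lie in $B_e$. Expose $A$ in a connected order. A hybrid on an edge with $j\ge1$ exposed vertices is forbidden with conditional probability at most $pq^{j-1}$. So $(A,Z)$ is active with probability at most
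\[
w'(A,Z):=2^{|Z|}(16p)^{|A|}(4q)^{\ex(A)}\le\kappa^{-2|V(A)|}w(A,Z).
\]

Now let $W=\bigcup_iV(A_i)$. We may assume that some leaf finds all the sets. Then $N[W]\cup N[Q]$ is local at every node, and by Lemma~\ref{lem:dom} we may replace $\PP$ by $\PP^W$. Refine the decision tree as follows. Just before it first inspects an edge meeting $V(A_i)$, read $\omega$ on $V(A_i)$, and call $i$ a \emph{success} if $(A_i,Z_i)$ is active for the current core. By (P1), a found set is a success.

All nodes have nonnegative mass. When $V(A_i)$ is read, none of its coordinates has been examined, so they are uniform given the node. Hence the product of $\one[i\text{ is a success}]/w'(A_i,Z_i)$ over the sets read so far is a supermartingale. The total mass is at most $\kappa^{2|W|}$, and the lemma follows.
\end{proof}

Call a connected set \emph{large} if it satisfies \eqref{eq:witness} and is not small. Put $\delta=4q^{-k^{3/2}/20}$.

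\begin{lemma}\label{lem:weights}
If $k$ exceeds an absolute constant, then $w(A,\varnothing)$ sums to at most $2$ over the small sets through any given vertex, and to at most $\delta$ over the large ones.
\end{lemma}

\begin{proof}
Let $y$ be as in Lemma~\ref{lem:count}. As $\ex(A)\le\min\{y^2,k^2/100\}$, we have $\ex(A)\le ky/10$, so $(4q)^{\ex(A)}\le q^{0.3ky}$. Since $D\le1/(100p)$, the sets with given $n\le R$ and $y$ contribute at most
\[
(17\ee/100)^n\bigl(100pk^2R^3q^{0.3k}\bigr)^y\le2^{-n}q^{-ky/2}
\]
for large $k$, uniformly in $q$. Sum over $n\ge1$ and $y\ge0$, noting that a large set has $n>r$ or $y\ge\sqrt k/10$.
\end{proof}

We now take three kinds of item: points, skeletons with $|Z|\le3z$ and weight $w(A,Z)$, and large sets with weight $w(A,\varnothing)/\delta$. For small $A$, the sum of $2^{|Z|}$ over the allowed $Z$ is at most $(3kr)^{3z}$. So Lemma~\ref{lem:web} applies with $\ell=kR$ and $\Lambda=11(3kr)^{3z}$.

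\begin{lemma}\label{lem:connect}
Consider a cut-off leaf with $t$ defects, and any $s$ vertices of $N[Q]$. There is a web of at most $10(s+t)$ items that has these vertices among its points and the $t$ selected witnesses as its large sets. Its items other than points are found and vertex-disjoint.
\end{lemma}

\begin{proof}
Two vertices are a \emph{hop} apart if they lie in one edge, or in one found skeleton with at most $z$ marks. Every vertex inspected by $\mathsf{Search}(U)$ is within four hops of $U$. So, after each step, every vertex of $N[Q]$ is within five hops of $e_0$ or a witness already selected. This applies to the $s$ given vertices and to the vertex at which each defect occurs. Start with the witnesses, the given points, and the intermediate vertices of these chains as points. These at most $5(s+t)$ items are connected to $e_0$ through hops.

Suppose that the current items do not form a web. Let $W_1$ be the union of the objects in the component of $e_0$, and $W_2$ the union of the rest. Some hop joins $W_1$ to $W_2$. No edge meets both, so a found skeleton with at most $z$ marks does. If $N[W_1]$ and $N[W_2]$ share a vertex, add it as a point. Otherwise add the skeleton given by Lemma~\ref{lem:tree}(ii), which is found in the same phase and avoids all current items. Each addition reduces the number of components, so there are at most $5(s+t)$ additions.
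\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:largek}]
Let $M=\lceil(6kRD\Lambda)^{10}\rceil$ and $m=4Ms$. Fix a word $b$ with $t$ ones. At each leaf of $\mathcal C_b$, apply Lemma~\ref{lem:connect} to every $s$-subset of $N[Q]$. There are at least $\binom ms$ subsets, and a web $\mathcal W$ arises from at most $2^{|\mathcal W|}$ of them. By Lemma~\ref{lem:found}, the leaves at which $\mathcal W$ arises have mass at most $\delta^t\prod_{I\in\mathcal W}a(I)$. Lemma~\ref{lem:web} gives
\[
\binom ms\PP(\mathcal C_b)\le\delta^tM^{s+t}.
\]
Since $\binom ms\ge(4M)^s$, it follows from \eqref{eq:words} that
\[
|\EE\phi_0|\le4^{-s}(1+M\delta)^{4m}\le4^{-s}\exp(16M^2\delta s).
\]
With absolute implied constants, $\log M=O(k\log^2r+k\log q)=O(k\log^2k\cdot\log q)$. On the other hand, $\log(1/\delta)=\frac1{20}k^{3/2}\log q-\log4$. Hence $16M^2\delta\le\ln2$ for all $q\ge2$ once $k\ge k_0$.
\end{proof}

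\section{Linear hypergraphs beyond the local lemma regime}\label{sec:beyond}

\subsection{Hardness}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $d=\lceil2^{k+2}/(k-1)\rceil$, so that $16\le d\le\Delta-1$. We define rooted tree-shaped formulas $\Phi_i$, starting from a single variable $\Phi_0$. The root of $\Phi_{i+1}$ lies in $d$ clauses. Each also contains the roots of $k-1$ fresh copies of $\Phi_i$, and is violated when the new root is $0$ and the others are all $1$.

Let $\ee^{-y_i}$ be the odds of the value $0$ at the root of a uniform solution of $\Phi_i$. Then $y_0=0$ and
\[
y_{i+1}=-d\ln\bigl(1-(1+\ee^{-y_i})^{1-k}\bigr)\ge\frac8{k-1}\bigl(1+\tanh(y_i/2)\bigr)^{k-1}.
\]
So $y_1>0$, and we claim that $y_{i+1}\ge2y_i$. For $y_i\le1$, use $\tanh(y_i/2)\ge0.4y_i$ and Bernoulli's inequality. For $1\le y_i\le2\ln k$, use $\frac8{k-1}1.4^{k-1}\ge4\ln k$. For larger $y_i$, the recursion gives $y_{i+1}\ge d(y_i-\ln k)\ge2y_i$.

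Let $G$ be an $n$-vertex graph of maximum degree $6$, with $i(G)$ independent sets. Choose $j=O(\log(n/\varepsilon))$ with $3nk2^n\ee^{-y_j}\le\varepsilon$. Then $\Phi_j$ has polynomial size, and its solutions can be counted exactly by recursion. Replace each edge $uv$ of $G$ by a clause on $u$, $v$ and the roots of $k-2$ fresh copies of $\Phi_j$, violated when all are $1$. The resulting formula is linear and has maximum degree at most $\Delta$.

Divide its number of solutions by the product of the counts for the copies. The quotient is the expected number of valid assignments to $V(G)$ when the copies are sampled independently. It lies between $i(G)$ and $i(G)+\varepsilon$. An FPRAS would therefore give one for $i(G)$ at maximum degree $6$, which implies $\mathbf{NP}=\mathbf{RP}$ by Sly's theorem \cite{Sly}.
\end{proof}

\begin{remark}\label{rem:potts}
Add $k-2$ private vertices to each edge of a graph. Up to a known factor, the colourings of the resulting linear hypergraph are counted by the Potts model with weight $1-q^{2-k}$ on monochromatic edges. For even $q\ge4$ and weight below $1-q/\Delta$, that model has no FPRAS on $\Delta$-regular graphs unless $\mathbf{NP}=\mathbf{RP}$ \cite{GSV}. So for such $q$, counting colourings of linear hypergraphs is hard when $\Delta>q^{k-1}$.
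\end{remark}

\subsection{Glauber dynamics for independent sets}

\begin{proof}[Proof of Theorem~\ref{thm:glauber}]
Define $\eta$ by $1/\eta=\frac{k-3}{k-1}2^{k-1}$. On $L^2(\mu)$, let $h_vf=f-\EE_\mu[f\mid x_{V\setminus\{v\}}]$, which is an orthogonal projection. Put $\cL=\sum_vh_v$ and $\cL_e=\sum_{v\in e}h_v$. The Glauber dynamics is $I-\cL/|V|$, and it is irreducible. If $u$ and $v$ share no edge, then $h_u$ and $h_v$ commute, so $h_uh_v\succeq0$. By linearity, any other pair lies in exactly one edge. Hence
\[
\cL^2\succeq\cL+\sum_e(\cL_e^2-\cL_e).
\]
We show that the nonzero eigenvalues of $\cL_e$ are at least $1-\eta$. Then $\cL^2\succeq(1-\eta\Delta)\cL$, which gives the gap and mixing in $O(|V|^2)$ steps. The FPRAS follows by the usual self-reduction \cite{JVV}, as each vertex is unoccupied with probability at least $1/2$ and deleting it, with its edges, preserves the class.

Fix the configuration outside $e$. Any other edge either forces one vertex of $e$ to be unoccupied or imposes nothing. If some vertex is forced, the conditional measure is a product and $\cL_e$ has integer eigenvalues. Otherwise the measure is uniform on a cube $\{\pm1\}^e$ with the corner $o=(1,\dots,1)$ removed.

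Extend a function $f$ on this set by letting $f(o)$ be its mean over the neighbours $o_v$ of $o$. Put $a_v=f(o_v)-f(o)$ and $a(S)=\sum_{v\in S}a_v$, so that $a(e)=0$. With counting measure, and with Fourier coefficients $\hat f$,
\[
\langle f,\cL_ef\rangle=2^k\sum_S|S|\hat f(S)^2-\tfrac12\|a\|^2,\qquad\|a\|^2=-2\sum_{S\ne\varnothing}\hat f(S)a(S).
\]
Since $\sum_{|S|=j}a(S)^2=\binom{k-2}{j-1}\|a\|^2$,
\[
\sum_{S\ne\varnothing}\frac{a(S)^2}{|S|-1+\eta}\le\Bigl(\frac1\eta+\sum_{j\ge2}\frac2j\binom{k-2}{j-1}\Bigr)\|a\|^2\le\Bigl(\frac1\eta+\frac{2^k}{k-1}\Bigr)\|a\|^2=2^{k-1}\|a\|^2.
\]
By Cauchy--Schwarz, $\frac12\|a\|^2\le2^k\sum_{S\ne\varnothing}(|S|-1+\eta)\hat f(S)^2$. Therefore
\[
\langle f,\cL_ef\rangle\ge(1-\eta)2^k\sum_{S\ne\varnothing}\hat f(S)^2\ge(1-\eta)\min_{\gamma\in\mathbb R}\sum_{x\ne o}(f(x)-\gamma)^2.\qedhere
\]
\end{proof}

\section{Concluding remarks}

The degree threshold for deterministic counting is now known up to a constant factor for independent sets, for CNF formulas, for colourings with even $q,k\ge4$, and for linear CNF formulas. We leave three matters open.
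\begin{itemize}
\item On linear hypergraphs, our deterministic bounds for independent sets and colourings are a factor of order $k$ below the hardness results. By Theorem~\ref{thm:hard}, an improvement must use more than the definition of an instance, such as monotonicity or the symmetry of the colours. We do not know how to derandomise Theorem~\ref{thm:glauber}.
\item The constants are not sharp, and the value of $k_0$ given by our proof is very large.
\item The exponent of the running time depends on $k$, $q$ and $\Delta$. For several spin systems on graphs, Yin and Zhang \cite{YZ} have removed the dependence on the degree.
\end{itemize}

\appendix
\section{Construction of skeletons}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
List $A$ in a connected order. For each edge after the first, choose one vertex that it shares with earlier edges, and join the edge to the first edge containing that vertex. This gives a tree $\cT$ with node set $A$. Let $Z_0$ collect, over all edges, the other vertices shared with earlier edges. Then $|Z_0|\le\ex(A)\le g$. For $v\notin Z_0$, the edges of $A$ containing $v$ form a star in $\cT$.

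Let $A'$ be a subtree, and let $\partial A'$ be the set of its nodes with a neighbour outside it. Put
\[
Z'=((Z\cup Z_0)\cap V(A'))\cup V(\partial A').
\]
If $e\in A'\setminus\partial A'$ shares a vertex $v\notin Z_0$ with another edge of $A$, it shares $v$ with a neighbour in $\cT$, which belongs to $A'$. By monotonicity of criticality, $(A',Z')$ is an active skeleton, with $|Z'|\le|Z|+g+k|\partial A'|$. It remains to choose subtrees with small boundary.

(i) Use depth-first order from the given edge, visiting the child with the largest subtree last. A boundary node of an initial segment is either its last node, or an ancestor of that node with an unvisited child. At each such ancestor, the path to the last node enters a subtree of at most half the size. So $|\partial A'|\le\log_2r+1$, and $|Z'|\le z$.

(ii) Colour a node red if it meets $W_1$, and blue if it meets $W_2$. Red and blue nodes are neither equal nor adjacent, so some component $C$ of uncoloured nodes has neighbours of both colours. Let $\cT'$ be the smallest subtree containing all coloured neighbours of $C$. These are its leaves, and its other nodes lie in $C$. Call a node of degree at least three in $\cT'$ a \emph{fork}.

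From any non-leaf node of $\cT'$, walk to a leaf by always entering the onward branch with the fewest leaves. The walk meets at most $\log_2r$ forks. Label the node with the colour of the leaf reached, and label leaves by their own colours. Some adjacent nodes have different labels, so there is a path from a red leaf to a blue leaf with at most $2\log_2r$ forks.

Let $A'$ be the interior of this path, together with all branches of $\cT$ hanging from the interior that contain no node of $\cT'$. Then $A'\subseteq C$, so $V(A')$ avoids $W_1\cup W_2$. It meets a red edge and a blue edge, and so meets $N[W_1]$ and $N[W_2]$. Finally, $\partial A'$ consists of forks on the path and the two ends of its interior. Thus $|\partial A'|\le2\log_2r+2$, and $|Z'|\le|Z|+2z$.
\end{proof}

\end{document}
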